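\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Rb}{\mathbb R}\newcommand{\Cb}{\mathbb C}\newcommand{\Qb}{\mathbb Q}
\newcommand{\Zb}{\mathbb Z}\newcommand{\Kb}{\mathbb K}\newcommand{\Ab}{\mathbb A}
\newcommand{\Fg}{\mathfrak g}\newcommand{\Fu}{\mathfrak u}\newcommand{\Fl}{\mathfrak l}
\newcommand{\Fh}{\mathfrak h}\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Rc}{\mathcal R}\newcommand{\Sc}{\mathcal S}\newcommand{\Hc}{\mathcal H}
\newcommand{\Jc}{\mathcal J}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\End}{End}
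\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\supp}{supp}
\title{The kernel of the characteristic homomorphism\\ for families of flat bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The cohomology of the truncated Weil algebra of $\gl(n)$ is a Hopf-cyclic cohomology, and its elements are characteristic classes of foliated bundles. We show that on families of flat bundles these classes obey relations which the Weil algebra does not predict. The $m$th Borel class annihilates the Chern form of every invariant polynomial that vanishes when $m$ eigenvalues coincide. We prove that these are all the relations between the Borel classes and the Chern forms of top transverse degree.

As a consequence, a proportion tending to one of the Gelfand--Fuks classes, that is, of the periodic Hopf-cyclic classes of the Connes--Moscovici Hopf algebra $\Hc_n$, vanishes on all $n$-parameter families of flat bundles of rank $n$. The relations cannot be detected at any finite order in the parameters.

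We also treat Haefliger's question on the injectivity of the characteristic homomorphism of a finite dimensional Lie algebra. For the Lie algebra of a unimodular real linear algebraic group, injectivity holds if and only if the Lie algebra is defined over a number field.
\end{abstract}

\section{Introduction}

A vector bundle of rank $n$ which is flat along the leaves of a foliation of codimension $q$ has characteristic classes. They are indexed by the cohomology of the truncated Weil algebra $W(\gl(n))_{[q]}$, see \cite{KT}. For $q=n$ this is the Gelfand--Fuks cohomology of the formal vector fields on $\Rb^n$. Connes and Moscovici \cite{CM} identified it with the periodic Hopf-cyclic cohomology $HP(\Hc_n)$.

In \cite{S}, S\"utl\"u interprets the truncated Weil complex of a Lie algebra as a Hopf-cyclic complex with coefficients. He also proves van Est theorems which express the Hopf-cyclic cohomology of Lie-Hopf algebras as Lie algebra cohomology. His stated aim is a theory of characteristic classes.

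Theorems of this kind compute the domain of a characteristic homomorphism. They leave open the basic question of the theory founded in \cite{BH}: is every nonzero class nonzero on some example? For a semisimple Lie algebra the answer is yes, by the existence of cocompact lattices \cite{B}. For a general Lie algebra the question goes back to Haefliger, see \cite{M,H}. For foliations many independent classes are known, see \cite{KT,Hu1,Hu2}, and for diffeomorphism groups a case of the question is raised again in \cite{N}. The examples are usually taken as evidence that Bott's vanishing theorem accounts for all the relations.

We show that this expectation fails for the simplest foliations, the fibrations, and that it fails for almost every class. A foliated bundle over a fibration is a family of flat bundles $E_x$ on a manifold $M$, depending on parameters $x_1,\dots,x_q$. It carries the Borel classes $b_m\in H^{2m-1}(M)$. Its derivatives $u_a\in H^1(M,\End E_x)$ give a class $P(u_1,\dots,u_q)\in H^q(M)$ for each invariant polynomial $P$ of degree $q$. Our main result, Theorem \ref{main}, is that
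\begin{equation}\label{relation}
b_m\cup P(u_1,\dots,u_q)=0\qquad\text{if}\qquad P\big(\diag(\underbrace{y,\dots,y}_{m},y_{m+1},\dots,y_n)\big)\equiv0,
\end{equation}
and that these relations generate all the others. The first instance says that the volume class kills the Goldman form on any family of representations of any group in $\SL(2,\Cb)$. We know of no earlier relations of this type.

We deduce the exact kernel of the characteristic homomorphism of fibrations on the span of the variable classes $h_1h_Ic_J$ (Theorem \ref{fibration}). We also deduce that a proportion tending to one of $HP(\Hc_n)$ vanishes on all $n$-parameter families (Corollary \ref{density}). For example, the class $h_nc_n$, which for $n=1$ is the Godbillon--Vey class, vanishes on all such families for every odd $n\ge3$.

The proof of \eqref{relation} is global. By theorems of Suslin \cite{Su} and Cheeger--Simons \cite{CS}, the left hand side is a logarithmic form on a variety of representations. By Deligne \cite{D}, such a form is determined by its residues at infinity. We then show that at infinity the flat bundle splits, near each point of $M$, into blocks on which the deformation is scalar. Small blocks kill the Borel form, and a large block kills $P$. Degenerating representations along valuations is the method of Morgan and Shalen \cite{MS}, developed in higher rank by Parreau \cite{P}. Its use together with Milnor $K$-theory appears in \cite{CCGLS}. The weighted frames of Section \ref{sec-split} are a concrete form of the norms of Goldman and Iwahori \cite{GI}.

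Finally we answer Haefliger's question for unimodular algebraic groups (Theorem \ref{finite}). In degree two, with coefficients, the question concerns abstractly split extensions, which were studied by Hochschild and Wigner \cite{HW}. The homology of nilpotent Lie groups made discrete is described in \cite{H}. The use of lattices and of field derivations is classical in this subject, and our contribution there is the criterion itself. Its positive half shows that \eqref{relation} is false for jets of families of every finite order.

We do not settle the original problem of Bott and Haefliger, in which the bundle is the normal bundle of an arbitrary foliation. We comment on it in Section \ref{sec-future}.

Section \ref{sec-prel} fixes the notation. Sections \ref{sec-log} and \ref{sec-split} contain the algebraic and the analytic halves of the proof, which are combined in Section \ref{sec-kernel}. Section \ref{sec-finite} deals with finite dimensional Lie algebras, and Section \ref{sec-comp} with examples.

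\section{Preliminaries}\label{sec-prel}

In this section we collect the characteristic classes to be used. General references are \cite{KT,F}.

\subsection{The truncated Weil algebra}

Let $\Rc=\Rb[c_1,\dots,c_n]$ be the ring of invariant polynomials on $\gl(n)$, where $\det(1+X)=\sum c_i(X)$. Let $\Rc^q$ be its part of degree $q$. We use the same letter for a homogeneous polynomial and for its polarization.

\begin{definition}
For $1\le m\le n$, we let $\Jc_m\subset\Rc$ be the ideal of polynomials that vanish on all diagonal matrices with $m$ equal entries. We put $\Jc_m^q=\Jc_m\cap\Rc^q$.
\end{definition}

Thus $0=\Jc_1\subset\Jc_2\subset\dots\subset\Jc_n$. For a set $I\subset\{1,\dots,n\}$ we use the convention $\max\emptyset=1$.

The cohomology of $W(\gl(n))_{[q]}$ is that of
\[
W_{n,q}=\wedge(h_1,\dots,h_n)\otimes\Rc/\Rc^{>q},\qquad dh_i=c_i .
\]
The subalgebra in which only the $h_i$ with $i$ odd occur is denoted by $WO_{n,q}$. The Vey basis of $H(W_{n,q})$ consists of $1$ and of the monomials
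\begin{equation}\label{vey}
h_Ic_J\qquad\text{with}\quad |J|\le q<|J|+\min I,\quad \min I\le\min J .
\end{equation}
Here $I$ is a nonempty set, and $J$ is a partition of $|J|$ with parts at most $n$.

Let $E$ be a real vector bundle of rank $n$ with a flat connection along the leaves of a foliation of codimension $q$. Extend it to a connection $\nabla$ with curvature $\Omega$, and choose a metric connection $\nabla'$. The characteristic homomorphism $k$ sends $c_i$ to $c_i(\Omega)$, and $h_i$ to the transgression of $c_i$ between $\nabla'$ and $\nabla$. It is defined on $WO_{n,q}$. If $E$ is trivialized and $\nabla'$ is the trivial connection, it is defined on $W_{n,q}$.

\subsection{Borel classes}

Let $(E,\nabla)$ be a flat complex vector bundle on $M$. For a Hermitian metric $H$ put $\theta=H^{-1}\nabla H\in\Omega^1(M,\End E)$. The class
\[
b_m(E)=[\Tr\theta^{2m-1}]\in H^{2m-1}(M,\Cb)
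\]
does not depend on $H$. Real bundles are complexified, and we write $b_I=\prod_{i\in I}b_i$. We need the following standard facts.

\begin{itemize}
\item[(B1)] For $m\ge2$ the class $b_m$ is constant along smooth paths of flat connections \cite{CS}.
\item[(B2)] If $\theta$ is a matrix of $1$-forms of size less than $m$, then $\theta^{2m-2}=0$. This is the Amitsur--Levitzki identity.
\item[(B3)] For $m$ odd, the restriction of $k(h_m)$ to a leaf represents a fixed nonzero multiple of $b_m$.
\item[(B4)] Let $\Kb$ be $\Rb$ or $\Cb$. Call $i$ \emph{admissible} if $\Kb=\Cb$ or $i$ is odd. There is a closed manifold $N$ with a flat $\SL(m,\Kb)$-bundle $V$ such that the classes $b_I(V)$, for the sets $I\subset\{2,\dots,m\}$ of admissible integers, are linearly independent.
\end{itemize}

In (B4) one takes a compact quotient of the symmetric space of $\SL(m,\Kb)$, see \cite{B}, and uses that invariant forms are harmonic.

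\subsection{Families of flat bundles}

Let $M$ be connected and let $q\ge1$. A \emph{formal family} on $M$ is a homomorphism
\[
\rho:\pi_1(M)\to\GL(n,\Kb[[x_1,\dots,x_q]]).
\]
Let $E_0$ be the flat bundle at $x=0$. The cocycles $\gamma\mapsto\partial_a\rho(\gamma)\,\rho(\gamma)^{-1}|_{x=0}$ define classes $u_a\in H^1(M,\End E_0)$. For $P\in\Rc^q$ the cup product gives $P(u_1,\dots,u_q)\in H^q(M,\Kb)$.

A \emph{smooth family} is a bundle on the product of $M$ with an open set of $\Rb^q$, flat along $M$. The Taylor series of its holonomy at any parameter value is a formal family. Let $\nabla_a$ be a covariant derivative in the direction $\partial_a$, and let $d^\nabla$ be the flat connection along $M$. Then the mixed curvature
\[
\Omega_a=[d^\nabla,\nabla_a]\in\Omega^1(M,\End E)
\]
represents $u_a$, up to a universal sign.

\section{Chern forms as logarithmic forms}\label{sec-log}

Our aim in this section is to show that the Chern forms of an algebraic family can be read off at infinity.

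Let $A$ be a commutative $\Cb$-algebra, with K\"ahler differentials $\Omega_A^\bullet$ over $\Cb$. Then $u(g)=dg\,g^{-1}$ is a $1$-cocycle on the discrete group $\GL(n,A)$, with values in $\gl(n)\otimes\Omega^1_A$. For $P\in\Rc^q$ we obtain a class with trivial coefficients
\[
P(u)=P(u\cup\dots\cup u)\in H^q(\GL(n,A),\Omega^q_A),
\]
which is natural in $A$. The cup product and the wedge product are both graded commutative. Hence the class attached to an invariant multilinear form depends only on its symmetrization, and so $(PQ)(u)=P(u)\cup Q(u)$. For the same reason, contracting $P(u)$ with $q$ derivations gives $q!\,P(u_1,\dots,u_q)$, where $u_a$ is the contraction of $u$ with the $a$th derivation.

For a field $F\supset\Cb$, let $L^q_F\subset\Omega^q_F$ be the $\Cb$-span of the forms $d\log f_1\wedge\dots\wedge d\log f_q$ with $f_i\in F^\times$.

\begin{lemma}\label{dlog}
For $P\in\Rc^q$ and $z\in H_q(\GL(n,F),\Cb)$ we have $\langle P(u),z\rangle\in L_F^q$.
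\end{lemma}

\begin{proof}
The assertion says that $P(u)$ comes from cohomology with coefficients in $L^q_F$. This property is preserved by sums and products, so we may take $P=c_q$ with $q\le n$.

By Suslin's theorem for infinite fields \cite{Su}, the map $H_q(\GL(q,F))\to H_q(\GL(n,F))$ is an isomorphism. Moreover, the homology product induces an isomorphism
\[
K_q^M(F)\cong H_q(\GL(q,F))/H_q(\GL(q-1,F)).
\]
So $H_q(\GL(n,F))$ is generated by classes coming from $\GL(q-1,F)$ and from the diagonal subgroup. The polynomial $c_q$ vanishes on $\gl(q-1)$. On the diagonal subgroup the cocycle $c_q(u)$ takes its values in $L^q_F$.
\end{proof}

We write $\Delta^*$ for a small punctured disc, and $D_a=t_a\,\partial/\partial t_a$ on $(\Delta^*)^q$.

\begin{lemma}\label{residue}
Let $U$ be a smooth irreducible complex affine variety. Let $\omega\neq0$ be a $\Cb$-linear combination of forms $d\log f_1\wedge\dots\wedge d\log f_q$, where the $f_i$ are units on $U$. Then there is a holomorphic map $\varphi:(\Delta^*)^q\to U$, with coordinates meromorphic at $0$, such that $\varphi^*\omega(D_1,\dots,D_q)$ has a nonzero limit as $t\to0$.
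\end{lemma}

\begin{proof}
Choose a smooth projective $X\supset U$ whose boundary $Y$ is a divisor with simple normal crossings. By \cite[\S3.2]{D}, the space $H^0(X,\Omega^q_X(\log Y))$ consists of closed forms and maps isomorphically onto $F^qH^q(U,\Cb)$. Each $d\log f_1\wedge\dots\wedge d\log f_q$ lies in this space, and its class is $(2\pi i)^q$ times an integral class. Therefore $0\ne[\omega]\in F^q\cap\overline{F^q}$.

In a mixed Hodge structure $F^q\cap\overline{F^q}\cap W_{2q-1}=0$. Hence $[\omega]\notin W_{2q-1}H^q(U)$. By the definition of the weight filtration, the $q$-fold residue of $\omega$ along some intersection of $q$ components of $Y$ is then nonzero. Take a general point of that intersection at which the residue is nonzero, and let $\varphi$ be a transversal coordinate polydisc through it.
\end{proof}

\section{Asymptotic splitting of flat bundles}\label{sec-split}

In this section $M$ is a compact connected manifold, possibly with boundary, and $K$ is the field of germs of meromorphic functions at $0\in\Cb^q$. We fix a homomorphism $\rho:\pi_1(M)\to\GL(n,K)$, and describe the flat bundles $E_t$ as $t$ tends to $0$ along a suitable path.

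\subsection{A valuation}

Choose $w_1,\dots,w_q>0$ linearly independent over $\Qb$, and put
\[
t(s)=(e^{-sw_1},\dots,e^{-sw_q}).
\]
A nonzero convergent power series has a unique monomial $ct^k$ for which $\sum k_aw_a$ is least. This least value defines a valuation $\nu:K^\times\to\Rb$. Choose $\Qb$-linear maps $p_a:\Rb\to\Rb$ with $p_a(w_b)=\delta_{ab}$. For every $f\in K^\times$ there are $c\neq0$ and $\varepsilon>0$ such that, as $s\to\infty$,
\begin{equation}\label{asym}
f(t(s))=c\,e^{-s\nu(f)}\big(1+O(e^{-\varepsilon s})\big),\qquad
\frac{D_af}{f}(t(s))=p_a(\nu(f))+O(e^{-\varepsilon s}).
\end{equation}
Indeed, both estimates are clear for power series, and they pass to quotients.

Only finitely many elements of $K^\times$ occur below. For large $s$ they are all holomorphic and nonzero near $t(s)$. In particular $E_t$ is a smooth family for $t$ near $t(s)$.

\subsection{Weighted frames}

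Let $\mathcal V$ be the local system of $K$-vector spaces defined by $\rho$. Take a finite trivializing cover, a flat basis on each of its members, and a subordinate partition of unity. This gives finitely many local flat sections $e_j$ of $\mathcal V$, and continuous functions $r_j:M\to[0,1]$ supported in the domain of $e_j$. At each $x$, the $e_j$ with $r_j(x)>0$ span $\mathcal V_x$.

For a set $S$ of $n$ indices consider the number
\begin{equation}\label{weight}
e^{-\nu(\det e_S)}\prod_{j\in S}r_j(x).
\end{equation}
The determinant is taken in any one flat basis near $x$. The number is $0$ if the determinant or some $r_j(x)$ vanishes. Let $\Sc(x)$ be the set of those $S$ for which \eqref{weight} is largest. It does not depend on the flat basis, and each of its members is a basis of $\mathcal V_x$. Since \eqref{weight} is continuous, $\Sc(y)\subset\Sc(x)$ for all $y$ near $x$.

We can therefore cover $M$ by finitely many connected open neighborhoods $N_v$ of points $x_v$, with two properties. First, $\Sc(y)\subset\Sc(x_v)$ for $y\in N_v$. Second, each $e_j$ with $r_j(x_v)>0$ is defined on all of $N_v$. For such $j$ we put $\mu_j^v=-\log r_j(x_v)$.

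\begin{lemma}\label{cramer}
Let $S,S'\in\Sc(x_v)$, and write $e_j=\sum_{i\in S}g_{ij}e_i$ on $N_v$ for $j\in S'$. If $g_{ij}\ne0$, then
\[
\delta_{ij}^v:=\nu(g_{ij})+\mu_j^v-\mu_i^v\ \ge\ 0 .
\]
\end{lemma}

\begin{proof}
Replacing $i$ by $j$ in $S$ multiplies the value of \eqref{weight} at $x_v$ by $e^{-\delta^v_{ij}}$. This value cannot increase.
\end{proof}

Choose two smooth partitions of unity $(\beta_v)$ and $(\gamma_v)$ with
\[
\supp\gamma_v\subset\{\beta_v>0\},\qquad \supp\beta_v\subset N_v .
\]
For each $y\in M$ choose a member of $\Sc(y)$. Choose also a neighborhood of $y$ that lies in $N_v$ if $y\in\supp\beta_v$, and misses $\supp\beta_v$ otherwise. By compactness we obtain a finite open cover $(U_\alpha)$ and index sets $S_\alpha$ such that
\begin{equation}\label{cover}
U_\alpha\cap\supp\beta_v\neq\emptyset\quad\Longrightarrow\quad U_\alpha\subset N_v\ \text{ and }\ S_\alpha\in\Sc(x_v).
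\end{equation}
For $j\in S_\alpha$ we then have the smooth functions on $U_\alpha$
\[
\ell_j=\sum_v\beta_v\,\mu_j^v,\qquad \lambda_{aj}=\sum_v\gamma_v\,p_a(\mu_j^v).
\]

Let $H^\alpha$ be the metric on $E_{t(s)}|_{U_\alpha}$ for which the frame
\[
f_j=e^{-s\ell_j}e_j,\qquad j\in S_\alpha,
\]
is orthonormal. Let $\nabla_a^\alpha$ be the covariant derivative in the direction $D_a$ given by $\nabla^\alpha_ae_j=-\lambda_{aj}e_j$ for $j\in S_\alpha$. With a partition of unity $(\chi_\alpha)$ subordinate to $(U_\alpha)$, put
\[
H=\sum_\alpha\chi_\alpha H^\alpha,\qquad \nabla_a=\sum_\alpha\chi_\alpha\nabla_a^\alpha .
\]
These define forms $\theta$ and $\Omega_a$ with values in $\End E_{t(s)}$, as in Section \ref{sec-prel}.

\subsection{The splitting}

We call a quantity \emph{negligible} if it is $O(e^{-\varepsilon s})$ for some $\varepsilon>0$, uniformly on the set considered.

\begin{proposition}\label{split}
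Let $x\in U_\alpha$. There is a partition of $S_\alpha$ into blocks such that the following holds on a neighborhood of $x$, in the frame $(f_j)$ and up to negligible terms.
\begin{itemize}
\item[(i)] The form $\theta$ is block diagonal, and it is $O(s)$.
\item[(ii)] Each $\Omega_a$ is diagonal, bounded, and scalar on every block.
\end{itemize}
\end{proposition}

\begin{proof}
Let $T=\{v: x\in\supp\gamma_v\}$. Choose a small compact connected neighborhood of $x$ in $U_\alpha$, on which $\gamma_v=0$ for $v\notin T$, and on which $\beta_v$ has a positive lower bound for $v\in T$. We may assume that it lies in $U_{\alpha'}$ whenever it meets $\supp\chi_{\alpha'}$. For $j$ in $S_\alpha$ or in one of these $S_{\alpha'}$, define the \emph{type} of $j$ to be the class of $(\mu_j^v)_{v\in T}$ in $\Rb^T$ modulo the constant vectors. The blocks are the sets of indices of equal type.

Fix such an $\alpha'$, and write $e_j=\sum_{i\in S_\alpha}g_{ij}e_i$ for $j\in S_{\alpha'}$. Then $f_j=\sum_iG_{ij}f_i$, where
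\[
G_{ij}=g_{ij}(t(s))\,e^{-s(\ell_j-\ell_i)},\qquad dG_{ij}=-s\,G_{ij}\,d(\ell_j-\ell_i).
\]
If $g_{ij}\ne0$, then \eqref{asym} gives
\[
G_{ij}=O\big(e^{-s\sum_v\beta_v\delta_{ij}^v}\big).
\]
By \eqref{cover} and Lemma \ref{cramer}, every term $\beta_v\delta^v_{ij}$ is nonnegative. So $G=O(1)$ and $dG=O(s)$, and for each pair $(i,j)$ one of the following holds.
\begin{itemize}
\item[(a)] $G_{ij}$ and $dG_{ij}$ are negligible.
\item[(b)] $\delta^v_{ij}=0$ for all $v\in T$.
\end{itemize}
In case (b) the indices $i$ and $j$ have the same type. Exchanging $\alpha$ and $\alpha'$ gives the same statements for $G^{-1}$.

The matrix of $H^{\alpha'}$ in the frame of $U_\alpha$ is $(G^{-1})^*G^{-1}$. It follows that the matrix of $H$ is bounded and uniformly positive, and that $dH=O(s)$. It also follows that $H$ and $dH$, and hence $H^{-1}$, are block diagonal up to negligible terms. The flat connection has the diagonal matrix $\Gamma=-s\diag(d\ell_j)$. Since
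\[
\theta=H^{-1}(dH-\Gamma^*H-H\Gamma),
\]
we obtain (i).

Next, for $j\in S_{\alpha'}$ we have
\[
(\nabla^\alpha_a-\nabla^{\alpha'}_a)f_j=\sum_{i:\,g_{ij}\neq0}G_{ij}\Big(\frac{D_ag_{ij}}{g_{ij}}+\lambda_{aj}-\lambda_{ai}\Big)f_i .
\]
By \eqref{asym} and the additivity of $p_a$, the bracket equals $\sum_{v\in T}\gamma_v\,p_a(\delta_{ij}^v)$ plus a negligible constant. In case (a) the bracket and its differential are bounded. In case (b) the bracket is a negligible constant. So in both cases the coefficient of $f_i$ is negligible together with its differential.

The same is then true of the matrix $B$ of $\nabla_a-\nabla_a^\alpha$. Consequently
\[
\Omega_a=-\diag(d\lambda_{aj})+dB+[\Gamma,B]
\]
equals $-\diag(d\lambda_{aj})$ up to negligible terms. Finally, $d\lambda_{aj}=\sum_{v\in T}p_a(\mu_j^v)\,d\gamma_v$ and $\sum_{v\in T}d\gamma_v=0$. Hence $d\lambda_{aj}$ depends only on the type of $j$, which proves (ii).
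\end{proof}

\begin{corollary}\label{limit}
Let $u_a(t)$ be the derivative of the family $E_t$ in the direction $D_a$. If $m\geq2$ and $P\in\Jc_m^q$, then
\[
\lim_{s\to\infty}\ b_m(E_{t(s)})\cup P\big(u_1(t(s)),\dots,u_q(t(s))\big)=0\qquad\text{in }H^{2m-1+q}(M,\Cb).
\]
\end{corollary}

\begin{proof}
Up to sign, the class is represented by $\Tr\theta^{2m-1}\wedge P(\Omega_1,\dots,\Omega_q)$. We apply Proposition \ref{split} near a point $x$. The first factor is $O(s^{2m-1})$ and the second is bounded.

If all blocks have size less than $m$, the first factor is negligible by (B2). Otherwise $P$ vanishes on the linear space of diagonal matrices that are scalar on the blocks. So does its polarization, and the second factor is negligible. Since $M$ is compact, the product tends to zero uniformly.
\end{proof}

\section{The kernel of the characteristic homomorphism}\label{sec-kernel}

We now combine the two preceding sections, first on a single fiber and then on the total space of a fibration.

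\subsection{Relations on a fiber}

\begin{proposition}\label{vanish}
For every formal family and every $P\in\Jc_m^q$ we have $b_m(E_0)\cup P(u_1,\dots,u_q)=0$.
\end{proposition}

\begin{proof}
Since $\Jc_1=0$, we may assume $m\ge2$. Every cycle lies in a compact submanifold with boundary, so we may assume that $M$ is compact. Then $\pi_1(M)$ is finitely generated. The entries of the matrices $\rho(\gamma)$ therefore generate a finitely generated $\Cb$-subalgebra $A$ of $\Cb[[x_1,\dots,x_q]]$. It is a domain. Let $F$ be its field of fractions.

Each complex point of $\operatorname{Spec}A$ defines a flat bundle on $M$, and $E_0$ is one of these. An irreducible variety is the image of a connected complex manifold, by resolution of singularities. So by (B1) all these bundles have the same Borel class $b=b_m(E_0)$.

Fix $z\in H_{2m-1+q}(M,\Cb)$ and put
\[
\omega=\langle b\cup\rho^*P(u),z\rangle\in\Omega^q_A .
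\]
Lemma \ref{dlog}, applied to the image of $b\cap z$, shows that the image of $\omega$ in $\Omega_F^q$ lies in $L^q_F$. Suppose that this image is nonzero. Apply Lemma \ref{residue} on a smooth affine open subset of $\operatorname{Spec}A$ on which the functions involved are units. Pulling back by $\varphi$ gives a homomorphism $\pi_1(M)\to\GL(n,K)$ for which
\[
\varphi^*\omega(D_1,\dots,D_q)(t)=q!\,\big\langle b_m(E_t)\cup P(u_1(t),\dots,u_q(t)),\,z\big\rangle
\]
has a nonzero limit as $t\to0$. This contradicts Corollary \ref{limit}.

So $\omega$ is a torsion element of $\Omega^q_A$. Contraction with $\partial_1,\dots,\partial_q$ is an $A$-linear map from $\Omega^q_A$ to the torsion free module $\Cb[[x_1,\dots,x_q]]$, and therefore kills $\omega$. Its value on $\omega$ at $x=0$ is $q!\,\langle b\cup P(u_1,\dots,u_q),z\rangle$. Since $z$ was arbitrary, the proposition follows.
\end{proof}

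We can now list all the relations.

\begin{theorem}\label{main}
Let $\Kb$ be $\Rb$ or $\Cb$. For each set $I\subset\{1,\dots,n\}$ of admissible integers let $P_I\in\Rc^q\otimes\Cb$. The following are equivalent.
\begin{itemize}
\item[(i)] $\sum_Ib_I(E_0)\cup P_I(u_1,\dots,u_q)=0$ for all formal families of rank $n$ over $\Kb$.
\item[(ii)] The same holds for all smooth families on closed manifolds.
\item[(iii)] $P_I\in\Jc_{\max I}\otimes\Cb$ for every $I$.
\end{itemize}
\end{theorem}

\begin{proof}
Proposition \ref{vanish} shows that (iii) implies (i), and (i) clearly implies (ii).

Suppose that $P_{I_0}\notin\Jc_m\otimes\Cb$, where $m=\max I_0$. Choose a real diagonal matrix $y$, with its first $m$ entries equal, such that $P_{I_0}(y)\ne0$. Take $(N,V)$ as in (B4). Let $V'$ be the bundle on $N\times S^1$ obtained by twisting $V$ with the line bundle of holonomy $2$ on $S^1$. The classes $b_I(V')$, for admissible $I\subset\{1,\dots,m\}$, are linearly independent. The others vanish by (B2).

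Let $\phi_a$ be the angles on the torus $T^q$. On $N\times S^1\times T^q$ consider the bundle $V'\oplus\Kb^{n-m}$ with the connections
\[
\nabla+y\sum_{a=1}^qx_a\,d\phi_a .
\]
They are flat, because $y$ is a parallel endomorphism. At $x=0$ we have $u_a=\pm[y\,d\phi_a]$. So the class in (ii) equals
\[
\pm\sum_{\max I\le m}P_I(y)\,b_I(V')\times[d\phi_1\wedge\dots\wedge d\phi_q],
\]
which is nonzero.
\end{proof}

\subsection{Secondary classes of fibrations}

By a \emph{family over $q$ parameters} we mean a fiber bundle $X\to B$ with closed fibers and $\dim B=q$, together with a real vector bundle $E\to X$ of rank $n$ that is flat along the fibers.

\begin{theorem}\label{fibration}
\begin{itemize}
\item[(i)] Let $m$ be odd and $P\in\Jc^q_m$. On every family over $q$ parameters, $k$ sends each multiple of $h_mP$ in $WO_{n,q}$ to an exact form. If $E$ is trivialized, the same holds in $W_{n,q}$.
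\item[(ii)] Let $I$ range over the sets of odd integers between $3$ and $n$, and let $P_I\in\Rc^q$. The class
\[
\sum_Ih_1h_IP_I\in H(WO_{n,q})
\]
vanishes on all families over $q$ parameters if and only if $P_I\in\Jc_{\max I}$ for all $I$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $\mathcal F^p$ be the ideal of forms on $X$ generated by the $p$-forms of $B$. Then $\mathcal F^{q+1}=0$, and $\mathcal F^q$ is the complex of fiberwise forms with values in $\wedge^qT^*B$.

The form $\zeta=k(h_mP)$ lies in $\mathcal F^q$. By (B3), on each fiber it represents a multiple of $b_m\cup P(u_1,\dots,u_q)$. So it is exact on each fiber, by Proposition \ref{vanish}. The Green operators of a fiberwise metric depend smoothly on the point of $B$. Hence $\zeta=d\xi$ with $\xi\in\mathcal F^q$. For any $I$ we have $k(dh_I)\wedge\xi\in\mathcal F^{q+1}=0$, so $k(h_I)\wedge\zeta$ is exact as well.

(ii) The condition is sufficient by (i). Suppose that $P_{I_0}\notin\Jc_m$, where $m=\max I_0$. Choose $y$ as in the proof of Theorem \ref{main}, now with $\Tr(y)P_{I_0}(y)\neq0$. Let $B=S^q\subset\Rb^{q+1}$, and let $\eta=\sum_{a=0}^qx_a\,d\phi_a$ be the standard contact form on $T^{q+1}\times S^q$.

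On $X=N\times T^{q+1}\times S^q$ take $E=V\oplus\Rb^{n-m}$ with the connection $\nabla+y\eta$. Its curvature is $y\,d\eta$, so it is flat along the fibers. Use a metric connection pulled back from $N$, for a unimodular metric. Then
\[
k(h_1P_I)=\pm\Tr(y)\,P_I(y)\ \eta\wedge(d\eta)^q .
\]
This form annihilates $\eta$ and $d\eta$. Modulo these two forms, $k(h_i)$ is the corresponding form of $V\oplus\Rb^{n-m}$ on $N$. So the class in (ii) is mapped to
\[
\Tr(y)\sum_{\max I\le m}\kappa_I\,P_I(y)\,b_I(V)\times[\eta\wedge(d\eta)^q],
\]
with constants $\kappa_I\neq0$. This is nonzero, because $\eta\wedge(d\eta)^q$ is a volume form.
\end{proof}

\begin{corollary}\label{density}
Let $Z_n$ be the subspace of $H(W_{n,n})$ that vanishes on all families over $n$ parameters with $E$ trivialized. Then
\[
\lim_{n\to\infty}\frac{\dim Z_n}{\dim H(W_{n,n})}=1 .
\]
\end{corollary}

\begin{proof}
Let $p$ be the partition function. The basis \eqref{vey} has $2^{n-1}p(n)$ elements with $\min I=1$. If $\min I=i\ge2$, then $J$ has no part equal to $1$, and $|J|$ takes at most $i$ values. There are $p(l)-p(l-1)$ partitions of $l$ without a part $1$, and $p(l-1)/p(l)\to1$. So the number of all the other basis elements is at most
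\[
1+\sum_{i\ge2}2^{n-i}\,i\cdot o(p(n))=o\big(2^np(n)\big).
\]

Fix $r$, and let $n\geq r+2$. Among the sets $I$ containing $1$, a proportion at least $1-2^{-\lfloor r/2\rfloor}$ contains an odd $m\ge n-r$. For such $I$ we have $h_I\Jc^n_m\subset Z_n$, by Theorem \ref{fibration}. The quotient $\Rc^n/\Jc_m^n$ embeds in the homogeneous polynomials of degree $n$ in $r+1$ variables. Its dimension is therefore at most $(n+1)^r=o(p(n))$. So the lower limit of the ratio is at least $1-2^{-\lfloor r/2\rfloor}$, for every $r$.
\end{proof}

\section{Finite dimensional Lie algebras}\label{sec-finite}

In this section we study the characteristic homomorphism of a finite dimensional real Lie algebra $\Fg$, with coefficients.

A \emph{$\Fg$-structure} on $M$ is a form $\omega\in\Omega^1(M,\Fg)$ with $d\omega+\frac12[\omega,\omega]=0$. It turns a finite dimensional $\Fg$-module $V$ into a flat bundle $V_\omega$, and it defines $k_\omega:H(\Fg,V)\to H(M,V_\omega)$. We call a class \emph{invisible} if every $k_\omega$ kills it. Haefliger's question is whether $0$ is the only invisible class in $H(\Fg,\Rb)$.

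Let $\Ab$ be the field of real algebraic numbers. Throughout the section, $\Fg$ is the Lie algebra of a connected real linear algebraic group $G$. We denote by $C=(C_{ij}^k)$ its structure constants in a basis $(X_i)$.

\begin{lemma}\label{lattice}
If $\Fg$ is defined over $\Ab$, then there is a $\Fg$-structure $\omega$ on a closed manifold such that $k_\omega$ is injective for all $V$.
\end{lemma}

\begin{proof}
Write $G=L\ltimes U$, with $L$ reductive and $U$ unipotent. There is a connected reductive group $R$, defined and anisotropic over $\Qb$, with a surjection $R_\Rb\to L$. For the semisimple part this is Borel's theorem \cite{B}. For the center one uses products of the norm one tori of $\Qb(\sqrt2)$ and $\Qb(i)$. The Lie algebra $\Fl$ is a direct factor of that of $R_\Rb$.

This factor, and the representation of $R_\Rb$ on the vector space $\Fu$, can be defined over $\Ab$. Consider the $R$-invariant nilpotent brackets on $\Fu$ for which $\Fl\ltimes\Fu\cong\Fg$. They form a nonempty semialgebraic set defined over $\Ab$, which has an $\Ab$-point by the Tarski--Seidenberg theorem. So we may assume that $\Fu=\Fu_0\otimes_{k_0}\Rb$, as a Lie algebra with an action of $R$, for a real number field $k_0$.

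Regard $\Fu_0$ as a Lie algebra over $\Qb$, and form the $\Qb$-group $Q=R\ltimes\exp\Fu_0$. Its Levi factor is anisotropic, so $Q(\Rb)$ has a cocompact lattice $\Lambda$, by \cite{BHC}. Since $\Fu$ is an $R$-invariant direct factor of $\Fu_0\otimes_\Qb\Rb$, the Lie algebra $\Fh$ of $Q(\Rb)$ has a split surjection onto $\Fg$. So $H(\Fg,V)\to H(\Fh,V)$ is injective.

The Maurer--Cartan form is an $\Fh$-structure on $\Lambda\backslash Q(\Rb)$. Integrating coefficients against the invariant probability measure gives a left inverse of its characteristic homomorphism. Its projection to $\Fg$ is the required $\omega$.
\end{proof}

\begin{lemma}\label{derivation}
For every derivation $D$ of the field $\Rb$, the class $[DC]\in H^2(\Fg,\Fg)$ is invisible.
\end{lemma}

\begin{proof}
Applying $D$ to the Jacobi identity shows that $DC$ is a cocycle. Let $\epsilon^2=0$, and make $\Rb[\epsilon]$ an $\Rb$-algebra through $\psi(a)=a+\epsilon Da$. Let $G'$ be the group of points of $G$ in this algebra. It is a closed group of matrices over $\Rb[\epsilon]$, hence a Lie group, and it is an extension of $G(\Rb)$ by the vector group $\Fg$. Its Lie algebra $\Fg'$ is free over $\Rb[\epsilon]$ on the $\psi(X_i)$, with structure constants $C+\epsilon DC$. Applying $\psi$ to the entries gives a section $G(\Rb)\to G'$, which is a homomorphism of abstract groups.

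A $\Fg$-structure $\omega$ is a flat principal $G(\Rb)$-bundle together with a smooth section. Applying $\psi$ to the holonomy gives a flat $G'$-bundle, which maps onto the first one with contractible fibers. So the section lifts, and we obtain a $\Fg'$-structure $\omega+\epsilon\eta$. The coefficient of $\epsilon$ in its Maurer--Cartan equation is
\[
d\eta+[\omega,\eta]+\tfrac12(DC)(\omega,\omega)=0 .
\]
This says that $k_\omega[DC]=0$.
\end{proof}

\begin{theorem}\label{finite}
For the Lie algebra $\Fg$ of a real linear algebraic group, the following are equivalent.
\begin{itemize}
\item[(i)] $\Fg$ has a basis with algebraic structure constants.
\item[(ii)] For every finite dimensional $V$, the only invisible class in $H(\Fg,V)$ is $0$.
\item[(iii)] The only invisible class in $H^2(\Fg,\Fg)$ is $0$.
\end{itemize}
If $\Fg$ is unimodular, they are also equivalent to the following.
\begin{itemize}
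\item[(iv)] The volume class in $H^{\dim\Fg}(\Fg,\Rb)$ is not invisible.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{lattice}, (i) implies (ii). Clearly (ii) implies (iii) and (iv). For unimodular $\Fg$ of dimension $d$, the pairing $H^2(\Fg,\Fg)\otimes H^{d-2}(\Fg,\Fg^*)\to H^d(\Fg,\Rb)$ is perfect. A product with an invisible class is invisible, so (iv) implies (iii).

Assume (iii). Let $Y$ be the smallest $\Ab$-variety of brackets that contains $C$. Then $C$ is a generic point of $Y$. Every derivation $\Ab(C)\to\Rb$ extends to $\Rb$, so the tangent space $T_CY$ consists of the vectors $DC$. By Lemma \ref{derivation} these are coboundaries. In other words, they lie in the tangent space $\gl(d)\cdot C$ of the orbit of $C$.

Since $C$ is generic, it has a Zariski open neighborhood in $Y$ whose points $C'$ are smooth, satisfy $T_{C'}Y\subset\gl(d)\cdot C'$, and have orbits of the same dimension. Along a smooth real path in this neighborhood we can solve $\dot C_t=A_t\cdot C_t$ with $A_t$ smooth. Integrating $A_t$ shows that the path stays in one orbit. The $\Ab$-points are dense in $Y(\Rb)$, so the orbit of $C$ contains one. This is (i).
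\end{proof}

\section{Computations}\label{sec-comp}

In this section we write out the relations in the first cases, and we show that they are of infinite order.

\begin{example}
Let $q=n\ge3$ be odd. The polynomial $n^nc_n-c_1^n$ lies in $\Jc_n$, and $h_nc_1^n=d(h_1h_nc_1^{n-1})$ in $WO_{n,n}$. By Theorem \ref{fibration}, the nonzero class $h_nc_n$ vanishes on every family over $n$ parameters.

For $n=3$ the space $\Jc^3_3$ is spanned by $c_1^3-3c_1c_2$ and $c_1^3-27c_3$. So the three basis elements of $H^{12}(WO_{3,3})$ satisfy
\begin{equation}\label{three}
h_1h_3c_1^3=3\,h_1h_3c_1c_2=27\,h_1h_3c_3
\end{equation}
on every family, and they satisfy no further relation.
\end{example}

\begin{example}
Let $\Fg$ have the basis $X_1,X_2,X_3,Y_1,Y_2,Y_3,Z$, with the nonzero brackets
\[
[X_2,X_3]=Y_1,\quad[X_3,X_1]=Y_2,\quad[X_1,X_2]=Y_3,\quad[X_i,Y_i]=a_iZ,
\]
where $a=(1,\pi,-1-\pi)$. This is a nilpotent Lie algebra. It is graded by $\Zb^3$, with homogeneous components of dimension one.

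Take $D$ with $D\pi=1$. If $DC$ were a coboundary, it would be the coboundary of a map of degree zero, hence of a diagonal map. The first three brackets then determine the eigenvalues on the $Y_i$, and the last three force $Da$ to be proportional to $a$. This is false. By Lemma \ref{derivation} and Theorem \ref{finite}, the volume class of $\Fg$ is invisible. So Haefliger's question has a negative answer in dimension seven.
\end{example}

Finally, let $\Fg_\infty=\gl(n,\Rb[[x_1,\dots,x_q]])$, and let $\Fg_l$ be its quotient of $l$-jets. A $\Fg_\infty$-structure is a formal solution $\omega=\omega_0+\sum x_a\omega_a+\cdots$ of the Maurer--Cartan equation.

\begin{corollary}
Let $m\le n$ be odd and let $0\ne P\in\Jc_m^q$. The cocycle
\[
\xi=\Tr\omega_0^{2m-1}\wedge P(\omega_1,\dots,\omega_q)
\]
is exact on every $\Fg_\infty$-structure. For each finite $l\ge1$ there is a $\Fg_l$-structure on a closed manifold on which it is not exact.
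\end{corollary}

\begin{proof}
A $\Fg_\infty$-structure defines a formal family with $u_a=\pm[\omega_a]$. By (B3), $\Tr\omega_0^{2m-1}$ represents a multiple of $b_m$. So the first assertion follows from Proposition \ref{vanish}.

The subalgebra $\gl(n)$ is reductive in $\Fg_l$ and is a retract of it. By \cite{HS}, $H(\Fg_l)=H(\gl(n))\otimes H(\Fg_l,\gl(n))$. The first factor of $\xi$ is nonzero in $H(\gl(n))$. The second is a relative cocycle. It is not exact, since its restriction to the abelian subalgebra of diagonal matrices is nonzero. So $[\xi]\neq0$ in $H(\Fg_l)$, and Lemma \ref{lattice} applies.
\end{proof}

\section{Future research}\label{sec-future}

Theorem \ref{fibration} does not extend unchanged to foliations with holonomy. For the normal bundle of the transversely projective foliation attached to a cocompact lattice of $\SL(4,\Rb)$, the classes $h_1h_3c_1^3$, $h_1h_3c_1c_2$ and $h_1h_3c_3$ are proportional to the Chern numbers $64$, $24$ and $4$ of $\Cb P^3$. This is incompatible with \eqref{three}.

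So whether $HP(\Hc_n)$ is detected by the normal bundles of foliations remains open. Our results show that, in the sense of Corollary \ref{density}, almost all of its classes can be detected only by foliated bundles whose foliation is not a fibration. It is natural to ask whether a weaker form of \eqref{relation} survives in the presence of holonomy. The first cases to decide are the class $h_3c_3$ and the three classes in \eqref{three}, for foliations of codimension three.

\begin{thebibliography}{99}
\bibitem{B} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963), 111--122.
\bibitem{BHC} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962), 485--535.
\bibitem{BH} R. Bott and A. Haefliger, \emph{On characteristic classes of $\Gamma$-foliations}, Bull. Amer. Math. Soc. 78 (1972), 1039--1044.
\bibitem{CS} J. Cheeger and J. Simons, \emph{Differential characters and geometric invariants}, Lecture Notes in Math. 1167, Springer, 1985, 50--80.
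\bibitem{CM} A. Connes and H. Moscovici, \emph{Hopf algebras, cyclic cohomology and the transverse index theorem}, Comm. Math. Phys. 198 (1998), 199--246.
\bibitem{CCGLS} D. Cooper, M. Culler, H. Gillet, D. Long and P. Shalen, \emph{Plane curves associated to character varieties of $3$-manifolds}, Invent. Math. 118 (1994), 47--84.
\bibitem{D} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.
\bibitem{F} D. B. Fuks, \emph{Cohomology of infinite-dimensional Lie algebras}, Consultants Bureau, 1986.
\bibitem{GI} O. Goldman and N. Iwahori, \emph{The space of $p$-adic norms}, Acta Math. 109 (1963), 137--177.
\bibitem{H} A. Haefliger, \emph{The homology of nilpotent Lie groups made discrete}, Ast\'erisque 113--114 (1984), 206--211.
\bibitem{HS} G. Hochschild and J.-P. Serre, \emph{Cohomology of Lie algebras}, Ann. of Math. 57 (1953), 591--603.
\bibitem{HW} G. Hochschild and D. Wigner, \emph{Abstractly split group extensions}, Pacific J. Math. 68 (1977), no.~2.
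\bibitem{Hu1} S. Hurder, \emph{Classifying foliations}, arXiv:0804.1240.
\bibitem{Hu2} S. Hurder, \emph{Rigid secondary characteristic classes}, arXiv:2403.09371.
\bibitem{KT} F. Kamber and Ph. Tondeur, \emph{Foliated bundles and characteristic classes}, Lecture Notes in Math. 493, Springer, 1975.
\bibitem{M} J. Milnor, \emph{On the homology of Lie groups made discrete}, Comment. Math. Helv. 58 (1983), 72--85.
\bibitem{MS} J. Morgan and P. Shalen, \emph{Valuations, trees, and degenerations of hyperbolic structures I}, Ann. of Math. 120 (1984), 401--476.
\bibitem{N} S. Nariman, \emph{The van Est isomorphism for diffeomorphism groups as homotopy descent}, arXiv:2612.10479.
\bibitem{P} A. Parreau, \emph{Compactification d'espaces de repr\'esentations de groupes de type fini}, Math. Z. 272 (2012), 51--86.
\bibitem{Su} A. A. Suslin, \emph{Homology of $GL_n$, characteristic classes and Milnor $K$-theory}, Lecture Notes in Math. 1046, Springer, 1984, 357--375.
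\bibitem{S} S. S\"utl\"u, \emph{Hopf-cyclic cohomology of bicrossed product Hopf algebras}, Ph.D. thesis, University of New Brunswick, 2013.
\end{thebibliography}

\end{document}
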